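# Lamellae minimize the Ohta–Kawasaki and Yukawa energies in every dimension and for an interval of compositions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Reggiani proved that periodic lamellae are the global minimizers of the sharp-interface Ohta–Kawasaki and Yukawa energies when the dimension is at most seven, the composition is $m=0$, and the domain is exactly compatible with the optimal period. We prove this in every dimension and for all $m$ in an interval around $0$ that does not depend on the domain. For the Ohta–Kawasaki energy we also show that minimizers are exactly lamellar for a set of torus sizes of positive density. The proofs rest on a local calibration built from the gradient of the potential.

## 1. Introduction

Let $d\ge2$, $\lambda\ge0$, $J>0$ and $|m|<1$. Let $\Omega$ be a flat torus $T=\mathbb R^d/\Lambda$ or a bounded domain. For $u\in BV(\Omega;\{\pm1\})$ set

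$$
\mathcal E(u)=J|Du|(\Omega)+\int_\Omega\big(|\nabla v|^2+\lambda^2v^2\big),\qquad -\Delta v+\lambda^2v=u-m,
$$

with Neumann conditions if $\Omega$ has a boundary. For $\lambda=0$ (Ohta–Kawasaki), $u$ is admissible if its mean is $m$. For $\lambda>0$ (Yukawa), every $u$ is admissible. At $m=0$ this is the energy of [R], divided by the coupling constant.

### Optimal lamellae

Put $q_\pm=1\mp m$. For $t>0$ with $\lambda t<1-|m|$, and for $w\ge0$, define

$$
s_\pm(w)=\sqrt{q_\pm^2-\lambda^2(t^2-w^2)_+},\qquad z_\pm(w)=\frac{(t^2-w^2)_+}{q_\pm+s_\pm(w)} .
$$

We determine $t$ by

$$
J=\int_0^t(z_++z_-)\,dw. \tag{1}
$$

The right side is continuous in $(t,m)$ and strictly increasing in $t$. For $\lambda=0$ we get $t=\big(\tfrac32J(1-m^2)\big)^{1/3}$. For $\lambda>0$, $m=0$ and $t=\lambda^{-1}\tanh(\lambda \ell/2)$, the right side equals

$$
\frac{\sinh\lambda \ell-\lambda \ell}{\lambda^3(1+\cosh\lambda \ell)},
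$$

which takes every value in $(0,\lambda^{-3})$. So if $\lambda^3J<1$, equation (1) has a unique solution for small $|m|$, and it is continuous in $m$. Set

$$
a_\pm=\int_0^t\frac{dw}{s_\pm(w)},\qquad k_*=\frac{\pi}{a_++a_-},\qquad \alpha_0=k_*a_+,
$$

$$
u_{k,\theta}(x)=\operatorname{sign}\big(\cos(k\cdot x+\theta)-\cos\alpha_0\big).
$$

The function $u_{k,\theta}$ is defined on $T$ when $k\in\Lambda^*=\{k:k\cdot\Lambda\subset2\pi\mathbb Z\}$. We call it an *optimal lamella* if $|k|=k_*$. Its layers then have widths $2a_+$ and $2a_-$. For $\lambda=0$ we have $\alpha_0=\pi(1+m)/2$, so $u_{k,\theta}$ has mean $m$ for every $k\ne0$.

### Previous results

The best previous result is due to Reggiani [R]. For $m=0$, $2\le d\le7$ and $\lambda^3J<1$, he proved $\mathcal E\ge t^2|\Omega|$ on cubic tori and Neumann cubes, with equality only for optimal lamellae. This identifies the minimizers for a discrete set of side lengths. The case $d\ge8$ is left open there.

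For $m\neq0$, global minimality of lamellae was known in one dimension [RW], for a single layer when the nonlocal term is weak [ST, AFM], and in thin domains [MS]. Alberti, Choksi and Otto [ACO] proved uniform distribution of the energy in large domains. Daneri and Runa [DR] proved stripe formation for a different isotropic energy, with power-law kernels near a critical coupling.

### New results

**Theorem 1.** *Let $d\ge2$, $\lambda\ge0$, $J>0$ and $\lambda^3J<1$. There is $m_0=m_0(d,\lambda^3J)>0$ such that the following holds for $|m|\le m_0$.*

*(a) On every flat torus, every admissible $u$ satisfies $\mathcal E(u)\ge t^2|T|$. Equality holds if and only if $u=u_{k,\theta}$ with $k\in\Lambda^*$ and $|k|=k_*$. If such a $k$ exists, these lamellae are exactly the global minimizers.*

*(b) On every box $\Omega=\prod_i(0,L_i)$ one has $\mathcal E(u)\ge t^2|\Omega|$. Equality holds if and only if $u=u_{k_*e_i,\theta}$ with $\theta\in\{0,\pi\}$ and $k_*L_i\in\pi\mathbb N$.*

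*(c) If $m=0$, then $\mathcal E(u)\ge t^2|\Omega|$ also on every smooth bounded convex domain.*

The case $m=0$ settles the question of [R] for all $d\geq 8$. The case $m\ne0$ is new already for $d=2,3$. The point is that $m_0$ does not shrink as the domain grows.

For $\lambda=0$ and $|m|\le m_0(d,0)$, the large-volume ground state energy density is therefore exactly $\big(\tfrac32J(1-m^2)\big)^{2/3}$. Optimizing (a) over $J$ gives the sharp interpolation inequality

$$
|Du|(T)^2\,\|u-m\|_{\dot H^{-1}(T)}^2\ \ge\ \tfrac13(1-m^2)^2|T|^3 .
$$

The second theorem relaxes the compatibility condition.

**Theorem 2.** *Let $\lambda=0$ and $|m|\le m_0(d,0)$. There is $c_0=c_0(d)\in(0,\frac12)$ with the following property. Let $k_1<k_2$ be consecutive elements of $\{|k|:k\in\Lambda^*\setminus\{0\}\}$. Suppose that $k_*\in[k_1,k_2]$ and $|k_*-k_i|\le c_0(k_2-k_1)$ for some $i\in\{1,2\}$. Then the global minimizers on $T$ are exactly the $u_{k,\theta}$ with $k\in\Lambda^*$ and $|k|=k_i$.*

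For cubic tori this covers a fraction $2c_0$ of every interval between consecutive compatible side lengths.

We do not compute $m_0$ or $c_0$, and we make no claim about the remaining side lengths. Some restriction on $m$ is needed, since droplets are favoured in the dilute regime [KMN].

### Method

The proof in [R] uses a radial Fourier certificate, whose positivity properties weaken as $d$ grows. We instead calibrate the perimeter by a field parallel to $\nabla v$. The error is linear in the mean curvature of the level sets of $v$. For $m=0$, the divergence structure of $(\Delta v)^2-|\nabla^2v|^2$ turns this error into a sum of squares. For $m\ne0$ a linear term of size $O(|m|)$ remains, and the main work is to bound it by the quadratic terms, uniformly in the volume.

The divergence structure, with gradient-dependent weights, is a standard tool for the $p$-Laplacian [CM, DPZZ]. A related Bochner argument appears in the solution of the liquid drop problem [CG]. The reflection argument for (b) is taken from [R].

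## 2. The calibration

Rescaling lengths by $t$ replaces $(\lambda,J,t)$ by $(\lambda t,J/t^3,1)$. We therefore assume $t=1$. We also assume that either $\lambda=0$ and $|m|\le\frac12$, or $(\lambda,m)$ lies in a fixed compact subset of $\{0<\lambda<1-|m|\}$. The constants $C,c>0$, and those in $\lesssim$ and $O(\cdot)$, depend only on $d$ and this parameter range. **They never depend on $T$ or $u$.**

Fix an admissible $u$ on $T$. Let $E_\pm=\{u=\pm1\}$, and let $\Gamma$ be the reduced boundary of $E_+$, with inner normal $\nu$. Thus $Du=2\nu\,\mathcal H_\Gamma$, where $\mathcal H_\Gamma$ is surface measure on $\Gamma$. A subscript $u$ selects the sign: $F_u=F_\pm$ on $E_\pm$. Write

$$
p=\nabla v,\quad w=|p|,\quad n=p/w,\quad A=\nabla^2v,\quad \sigma=\Delta v=\lambda^2v+m-u .
$$

We have $|\sigma|\le2$, by the maximum principle if $\lambda>0$. Hence $p$ is continuous and lies in $W^{1,l}$ for all $l<\infty$. On $\{w=0\}$ we set $n=0$; there $A=0$ almost everywhere. With $\Pi=I-n\otimes n$, put

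$$
A'=\Pi A\Pi,\quad b=\Pi An,\quad \tau=\operatorname{tr}A',\quad Y=\sigma p-Ap,\quad S=\sigma^2-|A|^2 .
$$

Almost everywhere,

$$
\nabla w=An=(\sigma-\tau)n+b,\quad Y=w(\tau n-b),\quad S=2\sigma\tau-\tau^2-2|b|^2-|A'|^2. \tag{2}
$$

For smooth $v$ one has $\operatorname{div}Y=S$. By mollification,

$$
\int_T(\phi S+\nabla\phi\cdot Y)=0\qquad\text{for all }\phi\in H^1(T). \tag{3}
$$

For $F\in C^1([0,\infty))$ with $F(0)=0$, let $F^\sharp=F/w-F'$. The chain rule gives $\operatorname{div}(F(w)n)=F'\sigma+F^\sharp\tau$. Applying the Gauss–Green formula on $E_+$ and $E_-$ to two such functions, we obtain

$$
\int_\Gamma(F_++F_-)(w)\,n\cdot\nu=-\int_Tu\,\big(F_u'(w)\sigma+F_u^\sharp(w)\tau\big). \tag{4}
$$

Define

$$
G_\pm(w)=2\int_0^wz_\pm,\qquad \kappa_\pm=\frac{G_\pm^\sharp}{s_\pm},\qquad \kappa=\kappa_+,\qquad \psi(w)=\frac1{w^2}\int_0^w\xi\,\kappa(\xi)\,d\xi .
$$

By (1), $0\le G_++G_-\le2J$, and the upper bound is attained exactly for $w\ge1$.

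**Lemma 3.** *The functions $\kappa$, $\psi$ and $\kappa-\psi$ are all $\gtrsim\min(w^2,w^{-2})$. Moreover $\kappa-\psi\ge\frac12\lambda^2\kappa^2$.*

*Proof.* For $w\le1$ we have $G_\pm^\sharp(w)=2\int_0^1(z_\pm(\xi w)-z_\pm(w))\,d\xi$. This gives

$$
\kappa_\pm(w)=2w^2\int_0^1\frac{(1-\xi^2)\,d\xi}{s_\pm(w)\,\big(s_\pm(w)+s_\pm(\xi w)\big)}. \tag{5}
$$

So $\kappa_\pm$ and $\psi$ are comparable to $w^2$. The ratio $s_+(\xi w)/w=(s_+(0)^2w^{-2}+\lambda^2\xi^2)^{1/2}$ decreases in $w$ and is at least $\lambda\xi$. Hence $\kappa$ is increasing and $\lambda^2\kappa\le2\int_0^1(1-\xi)\,d\xi=1$. It follows that $\psi\le\kappa/2$ and $\kappa-\psi\ge\kappa/2\ge\lambda^2\kappa^2/2$.

For $w\ge1$ we have

$$
\kappa_\pm=\frac{\kappa_\pm(1)}w,\qquad \psi\ge\frac{\psi(1)}{w^2},\qquad \kappa-\psi=\frac{\kappa(1)-\psi(1)}{w^2}.
$$

The claims follow from the case $w=1$. ∎

Let $g=uv-z_u(w)$, and define

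$$
\mathcal I=\int_\Gamma\big(2J-(G_++G_-)(w)\,n\cdot\nu\big),\qquad \mathcal R=\int_{E_-}s_-(\kappa_--\kappa_+)\,\tau,
$$

$$
\mathcal D=\mathcal I+\int_T\Big((w^2-1)_++\lambda^2g^2+(\kappa-\psi)\tau^2+\kappa|b|^2+\psi|A'|^2\Big).
$$

Every term of $\mathcal D$ is nonnegative, and $\mathcal R=0$ if $m=0$.

**Proposition 4.** *One has*

$$
\mathcal E(u)-|T|=\mathcal D-\lambda^2\int_T\kappa\,ug\,\tau+\mathcal R\ \ge\ \tfrac14\mathcal D+\mathcal R .
$$

*Proof.* The definitions give $s_\pm=q_\pm-\lambda^2z_\pm$ and $2q_\pm z_\pm-\lambda^2z_\pm^2=(1-w^2)_+$. Since $-u\sigma=q_u-\lambda^2uv$, we get

$$
\sigma=-us_u+\lambda^2ug,\qquad w^2+\lambda^2v^2-2uz_u\sigma=1+(w^2-1)_++\lambda^2g^2. \tag{6}
$$

Using (4) with $F_\pm=G_\pm$,

$$
\mathcal E(u)-|T|=\mathcal I+\int_T\big((w^2-1)_++\lambda^2g^2-us_u\kappa_u\tau\big).
$$

By (6), the last term contributes $\int\kappa\sigma\tau-\lambda^2\int\kappa ug\tau+\mathcal R$. Now take $\phi=\psi(w)$ in (3). Since $2\psi+w\psi'=\kappa$, formula (2) gives

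$$
\int_T\kappa\sigma\tau=\int_T\big((\kappa-\psi)\tau^2+\kappa|b|^2+\psi|A'|^2\big). \tag{7}
$$

This proves the identity. The inequality follows because Lemma 3 gives $\lambda^2\kappa|g\tau|\le2^{-1/2}\big(\lambda^2g^2+(\kappa-\psi)\tau^2\big)$. ∎

**Lemma 5.** *$\mathcal D=0$ if and only if $u$ is an optimal lamella. In that case $\mathcal E(u)=|T|$.*

*Proof.* Let $u$ be an optimal lamella. In each layer, let $w$ be the function of the distance to the midplane that solves $w'=s_u(w)$, $w(0)=0$. By the definition of $a_\pm$, $w=1$ on the interfaces. Since $z_\pm'=-w/s_\pm$ on $[0,1]$, the function $uz_u(w)$ is $C^1$, has gradient of length $w$, and solves the equation for $v$. Thus $\tau=0$ and $\mathcal D=0$, and Proposition 4 gives $\mathcal E(u)=|T|$.

Conversely, let $\mathcal D=0$, and lift everything to $\mathbb R^d$. Then $w\le1$ everywhere, and $w=1$, $\nu=n$ almost everywhere on $\Gamma$. By (6), $\sigma=-us_u(w)\neq0$ almost everywhere, so $\{w=0\}$ is a null set. On the open set $\{w>0\}$ we have $w^2|\nabla n|^2=|b|^2+|A'|^2=0$. So $n$ equals a constant $e$ on each component $O$ of this set.

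Locally in $O$, the function $v$, and hence $w$, depends only on $x\cdot e$. For $x\in O$, the set $\{x'\in O\cap(x+e^\perp):w(x')=w(x)\}$ is therefore open and closed in $x+e^\perp$. So $O=\{x\cdot e\in I\}$ for an open interval $I$, and $w'=-us_u(w)$ on $I$.

Thus $u$ is a function of $x\cdot e$ in $O$. It is nondecreasing because $\nu=e$. The function $w$ is positive and bounded, has $|w'|\ge c$, and vanishes at finite endpoints of $I$. Hence $u$ jumps exactly once. So $w$ rises from $0$ to $1$ over a length $a_-$, and then falls to $0$ over a length $a_+$.

These slabs are disjoint, hence parallel. They have equal width and cover almost all of $\mathbb R^d$, so they are contiguous. On their boundaries $w=0$, so $u$ does not jump there. Hence the orientations $e$ alternate, and $u$ is an optimal lamella. ∎

This already proves Theorem 1(a) for $m=0$ in every dimension. For $m\neq 0$ we need the following estimate, proved in Section 3.

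**Proposition 6.** *Let $r_\pm:[0,\infty)\to\mathbb R$. Suppose that $r_\pm(w)=w^2f_\pm(w^2)$ on $[0,1]$ with $\|f_\pm\|_{C^2[0,1]}\le K$, and that $|r_\pm(w)-r_\pm(1)|\le K\min(w-1,1)$ for $w\ge1$. Then*

$$
\Big|\int_Tr_u(w)\,\tau\Big|\lesssim K\,\mathcal D .
$$

*Proof of Theorem 1.* (a) Take $r_+=0$ and $r_-=s_-(\kappa_--\kappa_+)$. By (5), on $[0,1]$ the quotient $\kappa_\pm/w^2$ is one fixed smooth function of $(w^2,q_\pm,\lambda)$. Also $|q_+-q_-|=2|m|$, and $r_-=r_-(1)/w$ for $w\ge1$. So Proposition 6 applies with $K\lesssim|m|$. For $|m|\le m_0$ small enough, Proposition 4 gives

$$
\mathcal E(u)-|T|\ge\tfrac18\mathcal D . \tag{8}
$$

Lemma 5 identifies the equality cases.

(b) Reflect $u$ and $v$ evenly to the torus with periods $2L_i$. This creates no new interface, and the reflected $v$ solves the periodic equation. Energy and volume are both multiplied by $2^d$, so (a) applies. An optimal lamella on this torus is even in all coordinates exactly when it has the stated form.

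(c) Here $v\in W^{2,l}(\Omega)$ for all $l<\infty$, and $p$ is tangent to $\partial\Omega$. So (4) is unchanged. For smooth Neumann solutions, differentiating the boundary condition along $p$ shows that the outward normal component of $Y$ is $\mathrm{II}(p,p)\ge0$, where $\mathrm{II}$ is the second fundamental form of $\partial\Omega$. Approximating $u$ by smooth data, we obtain (3) with right side $\int_{\partial\Omega}\phi\,\mathrm{II}(p,p)$. Since $\psi\ge0$, (7) holds with "$\ge$". Hence $\mathcal E(u)-|\Omega|\ge\mathcal D/4\ge0$. ∎

## 3. Proof of Proposition 6

We first replace $\int r_u\tau$ by an integral of the form $\int f_u(w^2)S$. Identity (3) controls such integrals when $f_\pm$ satisfy one linear constraint. The remaining direction is controlled by a superharmonicity property inside each phase.

The proposition is unchanged on passing to a finite cover of $T$. So in its proof we may assume that balls of radius $10$ embed in $T$. This is used only in Lemma 9.

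Let $\vartheta=\min(|w-1|,1)$, and define $\varepsilon\ge0$ by

$$
\varepsilon^2=(w^2-1)_++\lambda^2g^2+\min(w^2,w^{-2})\big(\tau^2+|b|^2+|A'|^2\big).
$$

By Lemma 3, $\int\varepsilon^2\lesssim\mathcal D$. From (2) and (6),

$$
\begin{aligned}
&(w-1)_+\le\varepsilon,\qquad \sigma=-us_u+O(\varepsilon)&&\text{on }T,\\
&|Y|\lesssim\varepsilon,\qquad Ap=-us_up+O(\varepsilon),\qquad w^2S=-2us_uw^2\tau+O(\varepsilon^2)&&\text{on }\{w\le2\},\\
&w\lesssim\varepsilon,\qquad |A|\lesssim w\varepsilon\lesssim\varepsilon^2&&\text{on }\{w\ge2\}.
\end{aligned} \tag{9}
$$

### 3.1 Estimates on the interface

Below, $H^{-1}$ is the dual of $H^1(T)$ with its full norm.

**Lemma 7.**

*(a) $\int_\Gamma(\vartheta^2+1-n\cdot\nu)\lesssim\mathcal D$.*

*(b) Every continuous $\phi\in H^1(T)$ satisfies $\int_\Gamma\phi^2\lesssim\int_{E_+}(\phi^2+|\nabla\phi|^2)+\|\phi\|_\infty^2\mathcal D$.*

*(c) Let $j$ be a measure of the form $F_0+\operatorname{div}F_1$ with $|F_0|+|F_1|\lesssim1$. If $|j|\lesssim(\varepsilon+\varepsilon^2)\,dx+\vartheta\,\mathcal H_\Gamma$, then $\|j\|_{H^{-1}}^2\lesssim\mathcal D$.*

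*Proof.* (a) The integrand of $\mathcal I$ is at least $2J-(G_++G_-)(w)\gtrsim(1-w)_+^2$. It is also at least $2J(1-(n\cdot\nu)_+)\ge J(1-n\cdot\nu)$.

For $w\ge1$, $\vartheta^2$ is comparable to $F(w)=(1-1/w)_+^2$. We have

$$
|F'\sigma|+|F^\sharp\tau|\lesssim(w-1)_+(1+|\tau|/w)\lesssim\varepsilon^2 .
$$

So (4) gives $\int_\Gamma F\,n\cdot\nu\lesssim\mathcal D$. Since $F\le1$, also $\int_\Gamma F(1-n\cdot\nu)\lesssim\mathcal D$. Adding the two bounds proves (a).

(b) The field $X=(G_++G_-)(w)n$ satisfies $|X|\le2J$ and $|\operatorname{div}X|\lesssim1+\varepsilon$. Moreover

$$
2J\int_\Gamma\phi^2\le\|\phi\|_\infty^2\mathcal I-\int_{E_+}\operatorname{div}(\phi^2X).
$$

Now use $\phi^2\varepsilon\le\phi^2+\|\phi\|_\infty^2\varepsilon^2$.

(c) The kernel of $(1-\Delta)^{-1}$ on $\mathbb R^d$ and its gradient are integrable. So $\phi=(1-\Delta)^{-1}j\in H^1$ is continuous and $|\phi|\lesssim1$. By (a) and (b),

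$$
\|j\|_{H^{-1}}^2=\|\phi\|_{H^1}^2=\int\phi\,dj\lesssim\sqrt{\mathcal D}\,\|\phi\|_{H^1}+\mathcal D .
$$

The claim follows. ∎

**Lemma 8.** *There is a Lipschitz function $Z$ on $T$ with $\int_T\big(|Z-uz_u(w)|^2+|\nabla Z-p|^2\big)\lesssim\mathcal D$.*

*Proof.* For $\lambda>0$ take $Z=v$. For $\lambda=0$ set

$$
\hat z=\frac{1-\min(w,2)^2}{2(u-m)}=uz_u(w)+O(\varepsilon).
$$

This is a bounded $BV$ function. The singular part of $D\hat z$ is $O(\vartheta)\mathcal H_\Gamma$. Its absolutely continuous part is $1_{\{w<2\}}Ap/\sigma=1_{\{w<2\}}(p-Y/\sigma)$.

Apply Lemma 7(c) to each component of $D\hat z-1_{\{w<2\}}p$. Since $1_{\{w\ge2\}}w\lesssim\varepsilon$, we get $\|D\hat z-p\|_{H^{-1}}^2\lesssim\mathcal D$.

Let $Z=(1-\Delta)^{-1}(\hat z-\sigma)$. Then $\nabla Z-p=(1-\Delta)^{-1}(D\hat z-p)$, so $\|\nabla Z-p\|_{H^1}^2\lesssim\mathcal D$. Finally, $Z-\hat z=\operatorname{div}(\nabla Z-p)$. ∎

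From now on we replace $\varepsilon$ by $\varepsilon+|Z-uz_u|+|\nabla Z-p|$. The bound $\int\varepsilon^2\lesssim\mathcal D$, the estimates (9) and Lemma 7 remain valid.

### 3.2 An inequality inside each phase

Let $W=\{w\le\frac12\}$.

**Lemma 9.** *There is a set $N\subset W$ with $\int_N(1+|A|^2)\lesssim\mathcal D$ and $|A|\lesssim1$ on $W\setminus N$. There are also functions $f^0_\pm$ on $[0,\infty)$, vanishing on $[\frac14,\infty)$, with $\|f^0_\pm\|_{C^2}\lesssim1$ and $\int_0^1f_\pm^0=1$, such that for each sign*

$$
\int_{E_\pm}f^0_\pm(w^2)\,S+c\int_{(E_\pm\cap\{w\le1/4\})\setminus N}S^2\le C\mathcal D. \tag{10}
$$

*Proof.* The set $W$ may contain small pieces of interface. We handle them by mollifying.

*Step 1: mollification.* Let $\mu=\varepsilon^2dx+\vartheta^2\mathcal H_\Gamma$, so that $\mu(T)\lesssim\mathcal D$. Since $|\Delta v|\le2$, interior estimates give, for every $x$,

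$$
\int_{B_1(x)}|A|^2+\|p\|^2_{C^{0,1/2}(B_1(x))}\lesssim1+\int_{B_2(x)}w^2\lesssim1+\mu(B_2(x)). \tag{11}
$$

Let $U=\{x\in W:\mu(B_2(x))\le1\}$. By (11) there is a constant $\delta\in(0,\frac12)$ such that $w\le\frac34$ on $B_{2\delta}(x)$ for all $x\in U$. For such $x$ we have $|Du|(B_{2\delta}(x))\lesssim\mu(B_{2\delta}(x))$.

Fix a radial $\rho\in C_c^\infty(B_\delta)$ with $\rho\ge0$ and $\int\rho\,e^{\lambda x_1}dx=1$. A tilde denotes convolution with $\rho$. By the mean value property, this convolution reproduces solutions of $\Delta\phi=\lambda^2\phi$. So if $\Phi$ is the fundamental solution of $-\Delta+\lambda^2$ on $\mathbb R^d$, then $\Phi-\tilde\Phi$ is supported in $\overline B_\delta$. Since $(-\Delta+\lambda^2)p=Du$,

$$
p-\tilde p=\nabla(\Phi-\tilde\Phi)*u .
$$

Let $\bar u$ be the mean of $u$ on $B_{2\delta}(x)$. On $B_\delta(x)$ we may replace $u$ in this formula by $(u-\bar u)1_{B_{2\delta}(x)}$. The Calderón–Zygmund inequality gives

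$$
\|p-\tilde p\|_{W^{1,l}(B_\delta(x))}\lesssim\|u-\bar u\|_{L^l(B_{2\delta}(x))},\qquad l\in\{\tfrac d{d-1},2\}.
$$

For $l=d/(d-1)$, the right side is $\lesssim|Du|(B_{2\delta}(x))$ by the Sobolev–Poincaré inequality. For $l=2$, its square has the same bound, because $|u-\bar u|\le2$. Summing over a maximal $\delta$-separated subset of $U$ gives

$$
\int_U\Big(|p-\tilde p|+|A-\tilde A|+|A-\tilde A|^2+|\nabla\tilde u|+|\nabla^2\tilde u|\Big)\lesssim\mathcal D. \tag{12}
$$

By (11), $|\tilde A|\lesssim1$ on $U$. Also $\|\tilde\sigma\|_{C^2(T)}\lesssim1$.

*Step 2: the set $N$ and a cutoff.* Let $s_0=\min_\pm s_\pm(0)$. Let $N$ consist of the points $x\in W$ at which

$$
\mu(B_5(x))>1,\quad\text{or}\quad|A-\tilde A|>1,\quad\text{or}\quad|\tilde\sigma+us_u|>s_0/4 .
$$

At points of the first kind, (11) gives $\int_{B_1(x)}(1+|A|^2)\lesssim\mu(B_5(x))$. We sum this over a maximal $1$-separated set of such points. The other points of $N$ lie in $U$ and satisfy $1+|A|^2\lesssim|A-\tilde A|^2+\varepsilon^2$, by (9). Hence $\int_N(1+|A|^2)\lesssim\mathcal D$. On $W\setminus N\subset U$ we have $|A|\lesssim1$.

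Let $\chi_0$ be the indicator of $\{x:\mu(B_3(x))\le1\}$, convolved with a standard mollifier in $C_c^\infty(B_1)$. Let $\chi_1:\mathbb R\to[0,1]$ be smooth, equal to $0$ below $s_0/4$ and to $1$ above $s_0/2$. For the sign under consideration, put $\chi=\chi_0\,\chi_1(\mp\tilde\sigma)$. Then:

- $\|\chi\|_{C^2}\lesssim1$;
- $W\cap\operatorname{supp}\chi\subset U\cap\{|\tilde\sigma|\ge s_0/4\}$;
- near each $x\in W\setminus N$, the function $\chi$ is constant and equal to $1_{E_\pm}(x)$.

*Step 3: superharmonicity.* We have $\Delta\tilde A=\lambda^2\tilde A-\nabla^2\tilde u$ and $\tilde\sigma=\operatorname{tr}\tilde A$. Where $\tilde\sigma\ne0$, the matrix $M=\tilde A/\tilde\sigma$ therefore satisfies

$$
\operatorname{div}(\tilde\sigma^2\nabla M)=\tilde A\,\Delta\tilde u-\tilde\sigma\,\nabla^2\tilde u .
$$

So on $W\cap\operatorname{supp}\chi$,

$$
\operatorname{div}\big(\tilde\sigma^2\nabla(1-|M|^2)\big)=-2\tilde\sigma^2|\nabla M|^2+O(|\nabla^2\tilde u|)\le C|\nabla^2\tilde u| .
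$$

Choose a smooth nonincreasing $\zeta$ on $[0,\infty)$ with $\zeta(0)=1$, $\zeta'\le-1$ on $[0,\frac1{16}]$, and $\zeta=0$ on $[\frac14,\infty)$. Since $p\in H^1\cap C^0$ and $\Delta p=\lambda^2p-Du$, mollification gives the identity of measures

$$
\Delta\big(\zeta(w^2)\big)=\big(2\zeta'\,(|A|^2+\lambda^2w^2)+4\zeta''|Ap|^2\big)dx-2\zeta'\,p\cdot Du .
$$

Test the differential inequality with $\phi=\chi\,\zeta(w^2)\ge0$. By (12),

$$
\int\big(\tilde\sigma^2-|\tilde A|^2\big)\Big(\Delta\phi+2\frac{\nabla\tilde\sigma\cdot\nabla\phi}{\tilde\sigma}\Big)\le C\mathcal D. \tag{13}
$$

The singular part of $\Delta\phi$ contributes $O(|Du|(W))$, which is $O(\mathcal D)$ by Lemma 7(a). The absolutely continuous part of the integrand is $O(1+|A|^2)$, so $N$ also contributes $O(\mathcal D)$.

What remains is the integral over $W_\pm=(W\cap E_\pm)\setminus N$, where $\chi$ is locally $1$ and every factor is bounded. There we use $\nabla\tilde\sigma=\lambda^2\tilde p-\nabla\tilde u$, together with the following consequences of (9):

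$$
\frac1{\tilde\sigma}=-\frac u{s_u}+O(|A-\tilde A|+\varepsilon),\qquad Ap=-us_up+O(\varepsilon),\qquad |A|^2=s_u^2-S+O(\varepsilon).
$$

By (12), removing the remaining tildes and dropping $\nabla\tilde u$ costs $O(\mathcal D)$. Thus (13) becomes

$$
\int_{W_\pm}\Big(P_\pm(w^2)S+2|\zeta'(w^2)|S^2\Big)\le C\mathcal D+C\int_{W_\pm}\varepsilon|S|,
$$

where

$$
P_\pm(y)=\big(2s_\pm(0)^2+8\lambda^2y\big)\zeta'(y)+4\big(s_\pm(0)^2+\lambda^2y\big)\,y\,\zeta''(y).
$$

On $W_\pm\cap\{w\ge\frac14\}$, (9) gives $|S|\lesssim\min(1,\varepsilon+\varepsilon^2)\lesssim\varepsilon$. On $W_\pm\cap\{w\le\frac14\}$, Young's inequality absorbs $\varepsilon|S|$ into the $S^2$ term, at a cost $O(\mathcal D)$. Restoring $N$ in the term $P_\pm S$ also costs $O(\mathcal D)$.

Integration by parts gives $\int_0^1P_\pm=2s_\pm(0)^2$. So (10) holds with $f^0_\pm=P_\pm/(2s_\pm(0)^2)$. ∎

### 3.3 Conclusion

Let $y=\min(w^2,1)$. For a pair $f=(f_+,f_-)$ in $C^2[0,1]$ define

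$$
\mathcal L(f)=\int_{\{w\le2\}}f_u(y)\,S,\qquad\text{and let}\quad \mathcal S=\int_{\{w\le1/4\}\setminus N}S^2<\infty .
$$

On $\{\frac14\le w\le2\}$ we have $|S|\lesssim\varepsilon+\varepsilon^2$. With the bound on $N$ and Cauchy–Schwarz, this gives

$$
\int_{\{w\le2\}}\min(\varepsilon,1)\,|S|\lesssim\mathcal D+\sqrt{\mathcal D\mathcal S}. \tag{14}
$$

**Claim.** *If $\|f\|_{C^2}\lesssim1$ and $\int_0^1f_+=\int_0^1f_-$, then $|\mathcal L(f)|\lesssim\mathcal D+\sqrt{\mathcal D\mathcal S}$.*

Let $\bar f_\pm(y)=\int_0^1f_\pm(\xi y)\,d\xi$. Then $\bar f_\pm+y\bar f_\pm'=f_\pm$ and $\bar f_+(1)=\bar f_-(1)$. Regard $z_\pm$ and $s_\pm$ as smooth functions of $y\in[0,1]$. Then $dz_\pm/dy=-1/(2s_\pm)$, and at $y=1$ we have $z_\pm=0$, $s_\pm=q_\pm$. So we can define $h$ on $[-z_-(0),z_+(0)]$ by

$$
h(\pm z_\pm(y))=\bar f_\pm(y)-\beta y,\qquad \beta=\tfrac12\big(q_+\bar f_+'(1)+q_-\bar f_-'(1)\big).
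$$

Its derivative is $h'(\pm z_\pm)=\mp2s_\pm(\bar f_\pm'-\beta)$. The choice of $\beta$ makes $h'$ continuous at $0$. Hence $h$ extends to $\mathbb R$ with $\|h\|_{W^{2,\infty}}\lesssim1$.

Fix a smooth $\omega$ with $\omega=1$ on $[0,2]$ and $\omega=0$ on $[3,\infty)$. Apply (3) to

$$
\phi=\omega(w)\big(\beta w^2+h(Z)\big).
$$

On $\{2\le w\le3\}$ the integrand is $O(\varepsilon^2)$, by (9). On $\{w\le2\}$ we have $\phi=\bar f_u(y)+O(\min(\varepsilon,1))$. There, using $p\cdot Y=w^2\tau$ and (9),

$$
\nabla\phi\cdot Y=\big(2\beta Ap+h'(Z)\nabla Z\big)\cdot Y=-2us_u\bar f_u'(y)\,w^2\tau+O(\varepsilon^2)=\bar f_u'(y)\,w^2S+O(\varepsilon^2).
$$

So on $\{w\le2\}$ the integrand of (3) equals $f_u(y)S+O\big(\varepsilon^2+\min(\varepsilon,1)|S|\big)$. The Claim now follows from (14).

Put $\mathcal L_+=\mathcal L(f_+^0,0)$ and $\mathcal L_-=\mathcal L(0,f_-^0)$. The Claim gives $|\mathcal L_++\mathcal L_-|\lesssim\mathcal D+\sqrt{\mathcal D\mathcal S}$. Adding the two inequalities (10) then gives $\mathcal S\lesssim\mathcal D+\sqrt{\mathcal D\mathcal S}$, so $\mathcal S\lesssim\mathcal D$.

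Thus $|\mathcal L_++\mathcal L_-|\lesssim\mathcal D$, while (10) gives $\mathcal L_\pm\le C\mathcal D$. Hence $|\mathcal L_\pm|\lesssim\mathcal D$. Any pair $f$ satisfies the constraint in the Claim after we subtract a suitable multiple of $(f_+^0,0)$. Therefore

$$
|\mathcal L(f)|\lesssim\|f\|_{C^2}\,\mathcal D\qquad\text{for every pair }f. \tag{15}
$$

Finally, let $r_\pm$ be as in Proposition 6. By (9), $|r_u\tau|\lesssim K\varepsilon^2$ on $\{w\ge2\}$. On $\{w\le2\}$,

$$
r_u(w)\tau=f_u(y)w^2\tau+O(K\varepsilon^2)=-\frac{uf_u(y)}{2s_u}\,S+O(K\varepsilon^2).
$$

Applying (15) to the pair $\mp f_\pm/(2s_\pm)$ completes the proof. ∎

## 4. Proof of Theorem 2

Let $\lambda=0$. We keep the normalization $t=1$, so the optimal wave number is $k_0=\pi(1-m^2)/2$ and $\sigma=-uq_u$. The next lemma attaches to $u$ an approximate eigenfunction of the Laplacian that records the perimeter of $u$.

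**Lemma 10.** *There is $f\in H^1(T)$ such that $\|\Delta f+k_0^2f\|_{H^{-1}}^2\lesssim\mathcal D$ and*

$$
Q:=\int_T\big(|\nabla f|^2-k_0^2f^2\big)=k_0\big(\pi\mathcal H^{d-1}(\Gamma)-k_0|T|\big)+O(\mathcal D).
$$

*Proof.* Let $\alpha_\pm(w)=k_0w/q_\pm$. Then $\alpha_++\alpha_-=\pi w$ and $\alpha_+(1)=\alpha_0$. Put

$$
\varphi=u\cos\alpha_u(w),\qquad \eta=\sin\alpha_u(w)\,n .
$$

Define $h$ by $h(\pm z_\pm(w))=\pm\cos\alpha_\pm(w)$ for $0\le w\le1$. Then $h'(\pm z_\pm(w))=k_0\sin\alpha_\pm(w)/w$. Both expressions are smooth in $w^2$, and at $w=1$ each takes the same value for both signs. So $h$ extends to $\mathbb R$ with $\|h\|_{W^{2,\infty}}\lesssim1$. The function $f=h(Z)$, with $Z$ from Lemma 8, satisfies

$$
|f-\varphi|\lesssim\min(\varepsilon,1),\qquad|\nabla f-k_0\eta|\lesssim\varepsilon. \tag{16}
$$

The functions $r_\pm=(\sin\alpha_\pm)^\sharp$ satisfy the hypotheses of Proposition 6 with $K\lesssim1$, and

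$$
j:=\operatorname{div}\eta+k_0\varphi=r_u(w)\,\tau\,dx+(\sin\alpha_+-\sin\alpha_-)\,n\cdot\nu\,\mathcal H_\Gamma .
$$

Here $|r_u\tau|\lesssim\varepsilon+\varepsilon^2$ and $|\sin\alpha_+-\sin\alpha_-|\lesssim\vartheta$. So Lemma 7(c) applies to $j$. The first assertion follows from

$$
\Delta f+k_0^2f=\operatorname{div}(\nabla f-k_0\eta)+k_0j+k_0^2(f-\varphi).
$$

Expanding the squares of the differences in (16) and integrating by parts gives

$$
Q/k_0+k_0|T|=k_0\int_T(1+\cos2\alpha_u)-2\int f\,dj+O(\mathcal D). \tag{17}
$$

We turn both terms on the right into integrals over $\Gamma$. For the first, apply (4) to $F_\pm=\omega(w)(\alpha_\pm+\frac12\sin2\alpha_\pm)$, and Proposition 6 to $F_\pm^\sharp$. Since $|\{w\ge2\}|\lesssim\mathcal D$, this gives

$$
k_0\int_T(1+\cos2\alpha_u)=\int_\Gamma(F_++F_-)\,n\cdot\nu+O(\mathcal D).
$$

For the second, (16) and Proposition 6 give $\int fr_u\tau=\int\varphi r_u\tau+O(\mathcal D)=O(\mathcal D)$.

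To treat the surface part of $j$, let $\phi=f-\cos\alpha_+(\min(w,2))$. On $E_+\cap\{w<2\}$, (2) gives $\nabla\cos\alpha_+(w)=k_0\eta+O(|Y|)$. With (9) and (16), this yields $|\phi|+|\nabla\phi|\lesssim\varepsilon$ on $E_+$. By Lemma 7(a,b), $\int_\Gamma(f-\cos\alpha_0)^2\lesssim\mathcal D$. So replacing $f$ by $\cos\alpha_0$ in the surface integral costs $O(\mathcal D)$.

The right side of (17) is therefore $\int_\Gamma\Theta(w)\,n\cdot\nu+O(\mathcal D)$, where

$$
\Theta=F_++F_--2\cos\alpha_0\,(\sin\alpha_+-\sin\alpha_-).
$$

This function is smooth and bounded, with

$$
\Theta(1)=\pi,\qquad \Theta'(1)=\pi(1+\cos2\alpha_0)-2\pi\cos^2\alpha_0=0 .
$$

Hence $\Theta=\pi+O(\vartheta^2)$, and Lemma 7(a) finishes the proof. ∎

*Proof of Theorem 2.* Since $k_*$ is proportional to $J^{-1/3}$, the wave number $k_i$ is optimal for the parameter $J_0=J(k_*/k_i)^3$. Rescale so that $t=1$ for $J_0$. Then $k_i=k_0$. Let $\mathcal D$ be the defect defined with $J_0$.

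Put $\gamma=(k_2-k_1)/k_i$. Since $\Lambda^*$ is a lattice, $k_2\le2k_1$, so $\gamma\le1$. The hypothesis gives $|J-J_0|\lesssim c_0\gamma$.

Let $u$ be admissible, and let $f_k$ be the coefficients of the function $f$ of Lemma 10 in the orthonormal Fourier basis. Then

$$
Q=\sum_{k\in\Lambda^*}(|k|^2-k_0^2)|f_k|^2,\qquad\sum_{k\in\Lambda^*}\frac{(|k|^2-k_0^2)^2}{1+|k|^2}|f_k|^2\lesssim\mathcal D .
$$

If $i=1$, then $J\le J_0$. Every $|k|>k_0$ is at least $(1+\gamma)k_0$, so $Q\le C\mathcal D/\gamma$.

If $i=2$, then $J\ge J_0$. Every $|k|<k_0$ is at most $(1-\gamma)k_0$, so $Q\ge-C\mathcal D/\gamma$.

In both cases Lemma 10 gives

$$
2(J-J_0)\big(\mathcal H^{d-1}(\Gamma)-k_0|T|/\pi\big)\ge-Cc_0\mathcal D .
$$

Let $u_0=u_{k,\theta}$ with $k\in\Lambda^*$ and $|k|=k_0$. Its interface has area $k_0|T|/\pi$, and $\mathcal E_{J_0}(u_0)=|T|$. By (8),

$$
\mathcal E_J(u)-\mathcal E_J(u_0)=\mathcal E_{J_0}(u)-|T|+2(J-J_0)\big(\mathcal H^{d-1}(\Gamma)-k_0|T|/\pi\big)\ge\big(\tfrac18-Cc_0\big)\mathcal D .
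$$

Choose $c_0$ with $Cc_0<\frac18$. Then $u_0$ is a minimizer, and every minimizer has $\mathcal D=0$. Lemma 5 completes the proof. ∎

## References

[ACO] G. Alberti, R. Choksi, F. Otto, *Uniform energy distribution for an isoperimetric problem with long-range interactions*, J. Amer. Math. Soc. 22 (2009), 569–605.

[AFM] E. Acerbi, N. Fusco, M. Morini, *Minimality via second variation for a nonlocal isoperimetric problem*, Comm. Math. Phys. 322 (2013), 515–557.

[CG] O. Chodosh, M. Gianocca, *No compromise in the liquid drop model*, arXiv:2608.11517.

[CM] A. Cianchi, V. Maz'ya, *Optimal second-order regularity for the p-Laplace system*, arXiv:1810.08144.

[DPZZ] H. Dong, F. Peng, Y. R.-Y. Zhang, Y. Zhou, *Second order regularity for elliptic and parabolic equations involving p-Laplacian via a fundamental inequality*, arXiv:1908.01547.

[DR] S. Daneri, E. Runa, *A rigorous approach to pattern formation for isotropic isoperimetric problems with competing nonlocal interactions*, arXiv:2406.13773.

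[KMN] H. Knüpfer, C. B. Muratov, M. Novaga, *Low density phases in a uniformly charged liquid*, Comm. Math. Phys. 345 (2016), 141–183.

[MS] M. Morini, P. Sternberg, *Cascade of minimizers for a nonlocal isoperimetric problem in thin domains*, SIAM J. Math. Anal. 46 (2014), 2033–2051.

[R] D. Reggiani, *Global minimality of lamellae for isotropic Ohta–Kawasaki and Yukawa energies*, arXiv:2610.08485.

[RW] X. Ren, J. Wei, *On energy minimizers of the diblock copolymer problem*, Interfaces Free Bound. 5 (2003), 193–238.

[ST] P. Sternberg, I. Topaloglu, *On the global minimizers of a nonlocal isoperimetric problem in two dimensions*, Interfaces Free Bound. 13 (2011), 155–169.
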